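\documentclass[1p,times,sort&compress]{elsarticle}
\usepackage{amsfonts,amsmath,amsthm}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\TV}{TV}
\newcommand{\Nn}{\mathbb N}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\Rr}{\mathbb R}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Ee}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\hg}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{\|#1\|_{\mathbb T}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{example}{Example}[section]

\begin{document}
\begin{frontmatter}
\title{The palindromization map and the $S$-adic Pisot conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
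The palindromization map $\psi$ generates the standard Arnoux-Rauzy words. Over two letters these words code rotations of the circle. Over larger alphabets they need not code translations of a torus, because they can be unbalanced. We study whether imbalance is the only obstruction.

We prove that a standard Arnoux-Rauzy word over any alphabet codes a minimal toral translation, with its Rauzy fractal as a fundamental domain, as soon as infinitely many of its derived words are balanced with the same constant. No periodicity, recurrence, or genericity of the directive word is needed. The proof identifies the positions of the word with the spanning forests of a graph built on its palindromic prefixes.

We then show that the balance of the word itself is not sufficient. We construct a $2$-balanced Arnoux-Rauzy word over three letters, with a recurrent directive word, whose subshift does not have pure discrete spectrum. This disproves the $S$-adic Pisot conjecture in the form stated by Berth\'e, Steiner, and Thuswaldner in 2019.
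\end{abstract}
\end{frontmatter}

\section{Introduction}

The palindromization map $\psi$ of A.~de Luca \cite{deluca} reads a directive word from left to right. It appends each letter to the palindrome obtained so far and completes the result to the shortest possible palindrome. If each of the $d$ letters of the alphabet occurs infinitely often in the directive word, the limit is a standard Sturmian word when $d=2$, and a standard Arnoux-Rauzy word in general \cite{DJP,AR}. These words also govern the generalized map $\psi_X$ of A.~de Luca and A.~De Luca \cite{dLDL}, in which letters are replaced by the words of a code $X$. Indeed, the $X$-AR words defined in that paper are morphic images of Arnoux-Rauzy words over $\card(X)$ letters.

Sturmian words are the codings of irrational rotations of the circle. G.~Rauzy \cite{Rauzy} showed that the Tribonacci word $\psi((abc)^\omega)$ codes a translation of the two-dimensional torus, and the same was long expected of all ternary Arnoux-Rauzy words. J.~Cassaigne, S.~Ferenczi, and L.~Q.~Zamboni \cite{CFZ} then found Arnoux-Rauzy words which are not $C$-balanced for any $C$, so that no bounded fundamental domain can produce them. Some unbalanced Arnoux-Rauzy words are even weakly mixing \cite{CFM}.

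The expectation has been confirmed for several classes of balanced words. Periodic directive words over three letters were treated in \cite{BJS}. Over any alphabet they are covered by a theorem of M.~Barge \cite{Barge}, together with \cite{AD}. V.~Berth\'e, W.~Steiner, and J.~M.~Thuswaldner \cite{BST} treated almost all ternary Arnoux-Rauzy words, for ergodic measures of full support, as well as the linearly recurrent ones having a recurrent directive word. They extended the metric result to larger alphabets in \cite{BST2}.

The general theory of \cite{BST} requires that every prefix of the directive word reappear, followed by a tail which directs a $C$-balanced word, with $C$ fixed. The \emph{$S$-adic Pisot conjecture} of \cite[Section~3]{BST} asks for balance at the initial level only. It asserts that a primitive, algebraically irreducible, and recurrent sequence of unimodular substitutions whose language is balanced generates a subshift measurably conjugate to a toral translation.

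In this paper we show that, for Arnoux-Rauzy words, recurrence can be dispensed with, whereas a uniform bound on the balance cannot. Over any alphabet, a word codes a toral translation if infinitely many tails of its directive word direct $C$-balanced words (Theorem~\ref{thm:coding}). On the other hand, there is a $2$-balanced ternary Arnoux-Rauzy word which satisfies all the hypotheses of the conjecture and does not have pure discrete spectrum (Theorem~\ref{thm:counter} and its corollaries). Its directive word is not periodic, so the Pisot conjecture for a single substitution is not affected.

In Section~\ref{sec:forests} we define a directed graph on the palindromic prefixes of an Arnoux-Rauzy word. Its spanning forests correspond to positions in the word. Using the algorithm of D.~B.~Wilson \cite{Wilson}, we prove that for a balanced word the distant vertices of a random forest lie in a single tree.

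In Section~\ref{sec:coding} we deduce the coding theorem. It applies whenever the directive word is a product of blocks of bounded average length, each containing all the letters. It also applies to every ternary directive word with bounded runs. A corresponding result follows for $X$-AR words.

In Section~\ref{sec:blocks} we construct finite directive words, called mixing blocks, which combine an exact linear relation with a widely spread discrepancy.

In Section~\ref{sec:counter} we separate mixing blocks by long runs of one letter. The linear relation of each block hides the imbalance created by the next one, so the resulting word is balanced. The hidden imbalance is nevertheless enough to produce a continuous part in the spectrum.

\section{Notation and preliminaries}\label{sec:prelim}

Let $A$ be an alphabet of $d\geq2$ letters. The \emph{Parikh vector} $[w]\in\Zz^A$ of a word $w$ lists the number of occurrences of each letter in $w$. The \emph{height} $\hg v$ of $v\in\Rr^A$ is the sum of its coordinates, and $\|v\|$ is its maximum norm. We set
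\[E=\{v\in\Rr^A\mid\hg v=0\},\qquad \Gamma=E\cap\Zz^A,\]
and normalize the volume on $E$ so that the torus $E/\Gamma$ has volume $1$.

An infinite word is \emph{$C$-balanced} if $\|[w]-[w']\|\leq C$ for any two factors $w,w'$ of equal length. It is \emph{balanced} if this holds for some $C$. A $C$-balanced word has a vector $f$ of letter frequencies, and $\|[w]-|w|f\|\leq C$ for each of its factors $w$.

The \emph{subshift} $\Omega$ of a uniformly recurrent word is the set of two-sided sequences with the same factors, endowed with the shift $S$. If all factors have uniform frequencies, then $\Omega$ carries a unique invariant probability measure $\mu$. In that case the word has \emph{pure discrete spectrum} if the eigenfunctions of $S$ span $L^2(\mu)$. This holds whenever $(\Omega,S,\mu)$ is measurably conjugate to a translation of a compact abelian group.

\subsection{The palindromization map}

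Write $w^{(+)}$ for the shortest palindrome beginning with $w$. The map $\psi$ is given by $\psi(\varepsilon)=\varepsilon$ and $\psi(za)=(\psi(z)a)^{(+)}$ for $z\in A^*$ and $a\in A$. It extends to infinite words by passing to the limit. Throughout,
\[\Delta=a_0a_1a_2\cdots\]
is a word in which every letter occurs infinitely often, and $s=\psi(\Delta)$ is the \emph{standard Arnoux-Rauzy word} directed by $\Delta$. It is uniformly recurrent. We call $s_n=\psi(a_na_{n+1}\cdots)$ the $n$th \emph{derived word} of $s$.

Let $\sigma_a$ be the morphism such that $\sigma_a(a)=a$ and $\sigma_a(b)=ab$ for $b\neq a$. For $z=z_1\cdots z_k$ put $\sigma_z=\sigma_{z_1}\circ\cdots\circ\sigma_{z_k}$. Its matrix $M_z$, defined by $M_z[w]=[\sigma_z(w)]$, has determinant $1$. When $z=a_0\cdots a_{n-1}$ we write
\[\tau_n=\sigma_z,\qquad M_n=M_z,\qquad W_n=[\psi(z)],\qquad H_n=M_n[a_n].\]
Note that $\min_b|\tau_n(b)|\to\infty$. Justin's formula $\psi(zy)=\sigma_z(\psi(y))\psi(z)$ (see \cite{JP,J}) gives
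\[s=\tau_n(s_n),\qquad W_{n+1}=W_n+H_n.\]

Let $\lambda_n(b)$ be the largest $j<n$ such that $a_j=b$. If there is no such $j$, let $\lambda_n(b)$ be the letter $b$ itself, and put $W_b=-[b]$. Passing from $n$ to $n+1$ fixes $M_n[a_n]$ and adds $H_n$ to the other columns of $M_n$. Hence, by induction,
\begin{equation}\label{eq:columns}
M_n[b]=W_n-W_{\lambda_n(b)}.
\end{equation}

The \emph{broken line} $\cL$ of $s$ is the set of Parikh vectors of its prefixes. It has one point of each height $k\in\Nn$. Let $\cL_n$ be the broken line of $s_n$. The form of $\sigma_{a_0}$ shows that $\cL=M_1\cL_1+\{0,H_0\}$, so that
\begin{equation}\label{eq:line}
\cL=M_n\cL_n+\Sigma_n,\qquad \Sigma_n=\{0,H_0\}+\cdots+\{0,H_{n-1}\}.
\end{equation}
In particular, $\cL$ is the union of the sets $\Sigma_n$.

\subsection{The Rauzy fractal}

The cones $M_n\Rr_{\geq0}^A$ are nested. Fix a vector $f$ of height $1$ in their intersection, and put $f_n=M_n^{-1}f$ and $q_n=f_n/\hg{f_n}$. One has
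\begin{equation}\label{eq:freq}
f_n(a_n)=\hg{f_{n+1}},\qquad f_n(b)=f_{n+1}(b)\quad\text{for }b\neq a_n.
\end{equation}
Thus $f_n(b)$ is positive and non-increasing in $n$. Moreover, $\hg{f_n}\leq2\hg{f_{n+1}}$ and $q_n(a_n)\geq1/2$.

Let $\pi v=v-\hg vf$ be the projection onto $E$ along $f$. The \emph{Rauzy fractal} $R$ is the closure of $\pi\cL$, and we denote its diameter by $\delta(s)$. By \eqref{eq:line},
\begin{equation}\label{eq:delta}
\delta(s)=\sup\{\|\pi[w]\|\mid w\text{ a factor of }s\}=\max_{b\in A}\sum_{n\geq0}|(\pi H_n)_b|.
\end{equation}
The projection $\pi_n$ and the set $R_n$ are defined in the same way from $s_n$ and $q_n$. The maps $\pi M_n$ and $\pi_n$ have the same kernel. Hence $\pi M_n=L_n\pi_n$, where $L_n$ is the restriction of $\pi M_n$ to $E$ and is invertible.

\begin{lemma}\label{lem:balance}
The following hold.
\begin{enumerate}
\item If $s$ is $C$-balanced, then $f$ is its frequency vector and $\delta(s)\leq C$. If $\delta(s)$ is finite, then $s$ is $\lfloor2\delta(s)\rfloor$-balanced.
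\item For any $n$, the word $s$ is balanced if and only if $s_n$ is.
\item If $s$ is balanced, then its factors have uniform frequencies and the coordinates of $f$ are rationally independent.
\end{enumerate}
\end{lemma}
\begin{proof}
The vector $f$ is a convex combination of the vectors $[\tau_n(b)]/|\tau_n(b)|$. If $s$ is balanced, these tend to its frequency vector. The first statement now follows from \eqref{eq:delta}, and the second from \eqref{eq:delta} and the invertibility of $L_n$.

Let $s$ be balanced. Every $s_n$ has uniform letter frequencies. As $s=\tau_n(s_n)$ and $\min_b|\tau_n(b)|\to\infty$, the factors of $s$ have uniform frequencies. By \eqref{eq:delta} the sequence $\pi W_n$ converges, so that $\pi M_n[b]\to0$ by \eqref{eq:columns}. If $k\in\Zz^A$ and $k\cdot f=0$, then the integers $k\cdot M_n[b]=k\cdot\pi M_n[b]$ all vanish for large $n$. Hence $k=0$.
\end{proof}

Let $s$ be balanced. By the theorem of Gottschalk and Hedlund \cite{GH}, a continuous function with bounded sums along the orbits of a minimal system is a continuous coboundary. Thus there is a continuous map $\varphi:\Omega\to E$ such that
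\begin{equation}\label{eq:phi}
\varphi(Sx)=\varphi(x)+\pi[x_0].
\end{equation}
We normalize it to vanish at a point whose right half is $s$, so that $\varphi(\Omega)=R$. The vectors $\pi[b]$ all have the same class $\rho$ modulo $\Gamma$. By rational independence, the translation by $\rho$ of $E/\Gamma$ is minimal, and $\varphi\bmod\Gamma$ is a factor map onto it.

We say that $s$ \emph{codes a toral translation} if it is balanced, the translates of $R$ by $\Gamma$ tile $E$ up to a null set, and $\varphi\bmod\Gamma$ is one-to-one over almost every point of the torus. The pieces $\varphi(\{x\mid x_0=b\})$ are then essentially disjoint, and the translation acts on them by the vectors $\pi[b]$. Such a word has pure discrete spectrum.

For balanced $s$ and $v\in\Zz^A$, let $D(v)$ be the density of the heights at which $\cL$ and $\cL+v$ have different points. One has $D(-v)=D(v)$, $D(v+v')\leq D(v)+D(v')$, and
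\begin{equation}\label{eq:D}
D(v)=\mu\{x\mid\varphi(S^{\hg v}x)-\varphi(x)\neq\pi v\}.
\end{equation}

\section{Palindromic prefixes and spanning forests}\label{sec:forests}

For $x\in\Nn\cup A$ put $u(x)=f-\pi W_x$, and write $u_n(b)=u(\lambda_n(b))$. Then $u(b)=[b]$ for $b\in A$, and
\begin{equation}\label{eq:u}
\pi H_n=u(n)-u(n+1),\qquad \pi M_n[b]=u_n(b)-u(n).
\end{equation}
Taking $b=a_n$, and using $\pi M_nq_n=0$, we obtain
\begin{equation}\label{eq:harmonic}
2u(n)=u(n+1)+u_n(a_n),\qquad u(n)=\sum_{b\in A}q_n(b)u_n(b).
\end{equation}
Let $T_n$ be the simplex with vertices $u_n(b)$, $b\in A$. Thus $T_0$ is the set of probability vectors, and $\diam T_0=1$. A word is \emph{complete} if it contains every letter. The next lemma is a form of the contraction property of Arnoux-Rauzy matrices (cf.~\cite{AD}).

\begin{lemma}\label{lem:simplex}
The simplices $T_n$ are nested, and $u(m)\in T_n$ for $m\geq n$. If $a_n\cdots a_{n+l-1}$ is complete, then $\diam T_{n+l}\leq(1-2^{-l^2})\diam T_n$.
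\end{lemma}
\begin{proof}
One obtains $T_{n+1}$ from $T_n$ by replacing $u_n(a_n)$ with $u(n)$, which lies in $T_n$ by \eqref{eq:harmonic}. This proves the first assertion.

Let $c=a_{n+l-1}$ and $n\leq m<n+l$. By \eqref{eq:freq}, $f_m(c)\geq\hg{f_{n+l}}$, so that $q_m(c)\geq2^{-l}$. By induction on $m$, the barycentric coordinate of $u(m)$ at the vertex $u_n(c)$ of $T_n$ is at least $2^{-l(m-n+1)}$. Completeness implies that every vertex of $T_{n+l}$ is one of these points $u(m)$. Hence $T_{n+l}$ lies in a homothetic copy of $T_n$ of ratio $1-2^{-l^2}$.
\end{proof}

A sequence of letters $(t_0,\ldots,t_n)$ is \emph{admissible} if $t_k\in\{a_k,t_{k+1}\}$ for all $k<n$, i.e., if $t_k$ occurs in $\sigma_{a_k}(t_{k+1})$. The admissible sequences with $t_n=c$ correspond bijectively to the positions of $\tau_n(c)$. The prefix preceding the position has Parikh vector
\begin{equation}\label{eq:position}
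\sum_{k<n,\ t_k\neq a_k}H_k.
\end{equation}
By \eqref{eq:freq}, there is a probability $\Pp$ on infinite admissible sequences which gives mass $f_n(t_n)$ to each initial segment $(t_0,\ldots,t_n)$. Conditionally on such a segment with $t_n=a_n$, the sequence $(t_{n+1},t_{n+2},\ldots)$ has the law associated in the same way with $s_{n+1}$ and $q_{n+1}$.

An admissible sequence defines maps $\chi_n:A\to A$ as follows. The map $\chi_0$ is the identity, and
\begin{equation}\label{eq:chi}
\chi_{n+1}(a_n)=\chi_n(t_n),\qquad \chi_{n+1}(b)=\chi_n(b)\quad\text{for }b\neq a_n.
\end{equation}
If $\chi_n$ is constant, then so is $\chi_{n+1}$. We let $\epsilon_n$ be the probability that $\chi_n$ is not constant.

We shall use Wilson's theorem \cite{Wilson} in the following form. Take a finite directed graph with positive edge weights and a set of roots reachable from every vertex. A \emph{spanning forest} is a choice of one outgoing edge at each non-root vertex which creates no cycle. Its weight is the product of the weights of its edges. Begin with the roots alone, and treat the vertices in any fixed order. From each vertex run an independent random walk, with transition probabilities proportional to the weights, until it meets the part already built. Erase its loops and add the resulting path. The theorem says that each spanning forest is obtained with probability proportional to its weight.

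\begin{prop}\label{prop:wilson}
For all $n\geq0$ and $\alpha\in A$,
\[\Pp(\chi_n(b)=\alpha\text{ for all }b\in A)\geq\prod_{b\in A}u_n(b)_\alpha.\]
\end{prop}
\begin{proof}
Take the graph with vertex set $A\cup\{0,\ldots,n\}$ and root set $A$. Each $m<n$ has two edges of weight $1$, leading to $m+1$ and to $\lambda_m(a_m)$. For each $b\in A$, the vertex $n$ has an edge of weight $f_n(b)$ leading to $\lambda_n(b)$.

An edge leaving the set $\{m,\ldots,n\}$ ends at one of the vertices $\lambda_m(b)$. Hence, in a spanning forest, the path from $m$ first leaves this set at $\lambda_m(t_m)$, for a unique letter $t_m$. If $m<n$ points to $\lambda_m(a_m)$, then $t_m=a_m$. If it points to $m+1$, then $\lambda_{m+1}(t_{m+1})\neq m$, as there is no cycle. In that case $t_m=t_{m+1}\neq a_m$. Thus $(t_0,\ldots,t_n)$ is admissible and determines the forest.

Conversely, an admissible sequence selects edges by these rules. By downward induction on $m$, the path from $m$ leaves $\{m,\ldots,n\}$ at $\lambda_m(t_m)$, so there is no cycle. We have obtained a bijection, under which the weight of the forest is $f_n(t_n)$. Since $m$ and $\lambda_m(t_m)$ have the same root, \eqref{eq:chi} shows that $\chi_n(b)$ is the root of $\lambda_n(b)$.

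By \eqref{eq:harmonic}, the function $u$ is harmonic for the random walk, and $u(b)=[b]$ at the roots. Hence $u(x)_\alpha$ is the probability that the walk from $x$ ends at $\alpha$. Run independent walks from the $d$ vertices $\lambda_n(b)$ until they reach a root, and use their initial parts as the first walks of Wilson's algorithm. If all of them end at $\alpha$, then all these vertices are attached to the tree of $\alpha$. The inequality follows.
\end{proof}

\begin{thm}\label{thm:onetree}
If $s$ is balanced, then $\epsilon_n\to0$.
\end{thm}
\begin{proof}
By \eqref{eq:delta} and \eqref{eq:u}, the sequence $u(n)$ converges to a probability vector $u^*$. So does $u_n(b)$ for each $b$. Let $\mathcal C$ be the event that some $\chi_n$ is constant. The preceding proposition gives
\[\Pp(\mathcal C)\geq\sum_{\alpha\in A}(u^*_\alpha)^d\geq d^{1-d}.\]
The same bound holds for each derived word.

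Now condition on $t_0,\ldots,t_k$, and let $m\geq k$ be the first index such that $a_m=t_k$. Then necessarily $t_k=\cdots=t_m=a_m$, so the rest of the sequence has the law associated with $s_{m+1}$. For $n>m$ one has $\chi_n=\chi_{m+1}\circ\chi'_{n-m-1}$, where the maps $\chi'$ are those defined for $s_{m+1}$. Therefore
\[\Pp(\mathcal C\mid t_0,\ldots,t_k)\geq d^{1-d}.\]
By L\'evy's zero-one law, the left side converges almost surely to the indicator of $\mathcal C$. Hence $\Pp(\mathcal C)=1$.
\end{proof}

\section{Codings of toral translations}\label{sec:coding}

As in the method of balanced pairs (cf.~\cite{SS}), we compare words $y,y'$ with the same Parikh vector. Let $\dist(y,y')$ be the number of lengths at which their prefixes have different Parikh vectors. This is a distance, and it does not change when a common prefix or suffix is added.

Let $I_n(a,b;c)$ be the number of admissible sequences $(t_0,\ldots,t_n)$ such that $t_n=c$ and $\chi_n(a)\neq\chi_n(b)$. It is symmetric in $a$ and $b$. For a word $z$, let $I_n(a,b;z)$ be the sum of $I_n(a,b;c)$ over the letters $c$ of $z$, counted with multiplicity. If $a\neq b$, then \eqref{eq:chi} gives
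\begin{equation}\label{eq:I}
I_{n+1}(a,b;z)=
\begin{cases}
I_n(a,b;\sigma_{a_n}(z))&\text{if }a_n\notin\{a,b\},\\
\sum_{c\text{ in }\sigma_a(z)}I_n(c,b;c)&\text{if }a_n=a.
\end{cases}
\end{equation}

\begin{lemma}\label{lem:swap}
For all $a,b\in A$, $z\in A^*$, and $n\geq0$,
\[\dist(\tau_n(azb),\tau_n(bza))\leq I_n(a,b;za).\]
\end{lemma}
\begin{proof}
We may suppose $a\neq b$. For $n=0$ both sides equal $|z|+1$. Assume the result for $n$, and write $x=a_n$ and $\sigma=\sigma_x$.

\smallskip\noindent
Case 1. $x\notin\{a,b\}$. Then $\sigma(azb)=xa\sigma(z)xb$ and $\sigma(bza)=xb\sigma(z)xa$. By induction, their images under $\tau_n$ are at distance at most $I_n(a,b;\sigma(z)xa)=I_{n+1}(a,b;za)$.

\smallskip\noindent
Case 2. $x=a$. With $y=\sigma(za)$ one has $\sigma(azb)=ayb$ and $\sigma(bza)=aby$. Move $b$ across $y$ one letter at a time. After applying $\tau_n$, crossing a letter $c$ costs $\dist(\tau_n(cb),\tau_n(bc))\leq I_n(c,b;c)$. By \eqref{eq:I}, the total is at most $I_{n+1}(a,b;za)$.

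\smallskip\noindent
Case 3. $x=b$. By symmetry, Case 2 gives the bound $I_{n+1}(a,b;zb)$. Since $\sigma(zb)$ is a prefix of $\sigma(za)$, this is at most $I_{n+1}(a,b;za)$ by \eqref{eq:I}.
\end{proof}

\begin{cor}\label{cor:D}
If $s$ is balanced, then $D(M_n([a]-[b]))\leq\epsilon_n$ for all $a,b\in A$.
\end{cor}
\begin{proof}
Fix $n$, and let $z$ be a long prefix of $s_n$. By the lemma, the lines $M_n[a]+\cL$ and $M_n[b]+\cL$ differ at no more than $I_n(a,b;z)+O(1)$ heights up to $|\tau_n(z)|$. As $[z]/|\tau_n(z)|$ tends to $f_n$, the density of these heights is at most
\[\sum_{c\in A}f_n(c)I_n(a,b;c)=\Pp(\chi_n(a)\neq\chi_n(b))\leq\epsilon_n.\qedhere\]
\end{proof}

\begin{thm}\label{thm:coding}
Let $s$ be a standard Arnoux-Rauzy word over any alphabet. If there is a constant $C$ such that infinitely many derived words $s_n$ are $C$-balanced, then $s$ codes a toral translation. Moreover, $D(v)\to0$ as $\pi v\to0$.
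\end{thm}
\begin{proof}
By Lemma~\ref{lem:balance}, $s$ is balanced. Let $\Gamma_C=\{\gamma\in\Gamma\mid\|\gamma\|\leq C+1\}$. This set is finite, and each of its elements is a sum of at most $d(C+1)$ vectors $[a]-[b]$. By Corollary~\ref{cor:D}, there is a constant $C'$, independent of $n$, such that
\begin{equation}\label{eq:excess}
\sum_{\gamma\in\Gamma_C}D(M_n\gamma)\leq C'\epsilon_n.
\end{equation}

Take $n$ such that $s_n$ is $C$-balanced, so that $\diam R_n\leq C$. Let $B$ be the open unit ball of $E$, and put $O=R+L_nB$. We claim that every $p\in\Zz^A$ of sufficiently large height with $\pi p\in O$ lies in $\cL+M_n\Gamma_C$.

By \eqref{eq:line}, $R=\pi\Sigma_n+L_nR_n$. As $M_n$ is unimodular, we can write $p=h+M_np'$ with $h\in\Sigma_n$, $p'\in\Zz^A$, and $\pi_np'\in R_n+B$. Since $\pi_np'$ is bounded and $\hg p$ is large, $\hg{p'}\geq0$. Let $p''$ be the point of $\cL_n$ with the same height as $p'$. Then $p'-p''=\pi_n(p'-p'')$ belongs to $\Gamma_C$, and $h+M_np''\in\cL$ by \eqref{eq:line}. This proves the claim.

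By the claim and \eqref{eq:excess}, the number of $p\in\Zz^A$ with $0\leq\hg p<N$ and $\pi p\in O$ is at most $(1+C'\epsilon_n)N+o(N)$. On the other hand, $\pi$ maps the lattice points of height $k$ bijectively onto the coset $k\rho$ of $\Gamma$. The sequence $k\rho$ is equidistributed and $O$ is open, so the same number is at least $N\vol(O)-o(N)$. Hence
\[\vol(R)\leq1+C'\epsilon_n.\]
This holds for infinitely many $n$, and Theorem~\ref{thm:onetree} yields $\vol(R)\leq1$.

Since $R$ projects onto the torus, almost every point of the torus has exactly one lift in $R$. Thus the translates of $R$ tile $E$. For almost every point, the lift is unique along the whole orbit. If $x\in\Omega$ lies over such a point, then all the values $\varphi(S^kx)$ are determined, and so is $x$ by \eqref{eq:phi}. Hence $s$ codes a toral translation.

Finally, if $\pi v\in L_nB$, then $\pi(\cL+v)\subseteq O$. The claim and \eqref{eq:excess} give $D(v)\leq C'\epsilon_n$, which proves the last assertion.
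\end{proof}

\begin{cor}\label{cor:average}
Suppose that $\Delta=z_0z_1\cdots$, where each $z_i$ is complete and $|z_0\cdots z_{k-1}|=O(k)$. Then $s$ satisfies the hypothesis of Theorem~\ref{thm:coding}, and so codes a toral translation.
\end{cor}
\begin{proof}
Put $n_k=|z_0\cdots z_{k-1}|$, and choose an integer $l$ such that $n_k-lk\to-\infty$. Infinitely many terms of this sequence are at least as large as all the later ones. For the corresponding $k$ one has $n_{k+i}-n_k\leq li$ for all $i\geq0$. It is therefore enough to bound $\delta(s)$ in terms of $l$, assuming that $n_i\leq li$ for all $i$.

Under this assumption, at least half of the first $i$ blocks have length at most $2l$. By \eqref{eq:u} and Lemma~\ref{lem:simplex}, for $m\geq li$ one has
\[\|\pi H_m\|\leq\diam T_m\leq(1-2^{-4l^2})^{i/2}.\]
The required bound follows from \eqref{eq:delta}.
\end{proof}

\begin{example}
The corollary applies to every directive word in which each letter occurs with bounded gaps. By the ergodic theorem it also applies to almost every directive word, for any shift-invariant probability measure on the directive words of Arnoux-Rauzy words.

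Over three letters, if no run of a letter in $\Delta$ is longer than $h$, then $s$ is $(2h+1)$-balanced \cite{BCS}. The same then holds for each derived word. Hence Theorem~\ref{thm:coding} applies to all such $\Delta$, even when one letter is arbitrarily rare.
\end{example}

Let $X$ be a finite maximal prefix code, and let $y=x_1x_2\cdots$ be a sequence in which each word of $X$ occurs infinitely often. The \emph{$X$-AR word} $\psi_X(y)$ is the limit of the palindromes defined by $\psi_X(\varepsilon)=\varepsilon$ and $\psi_X(x_1\cdots x_n)=(\psi_X(x_1\cdots x_{n-1})x_n)^{(+)}$. It is proved in \cite[Section~5]{dLDL} that $\psi_X(y)=\kappa(s)$, where $\kappa$ is a non-erasing morphism and $s$ is directed by a tail of $y$, viewed as a word over the alphabet $X$.

\begin{cor}
If $y$, viewed as a word over $X$, satisfies the hypothesis of Corollary~\ref{cor:average}, then $\psi_X(y)$ has pure discrete spectrum.
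\end{cor}
\begin{proof}
Theorem~\ref{thm:coding} applies to $s$, and $\kappa(s)$ inherits uniform recurrence and uniform frequencies from $s$. Put $k(v)=\sum_bv_b|\kappa(b)|$. Every edge common to $\cL$ and $\cL+v$ gives a block on which $\kappa(s)$ agrees with its shift by $k(v)$. These two words therefore differ on a set of density $O(D(v))$.

For each $\eta>0$, the integers $k(v)$ with $\|\pi v\|<\eta$ have bounded gaps, by the minimality of the translation by $\rho$. Hence the indicator of each cylinder has a relatively compact orbit in $L^2$. This is equivalent to pure discrete spectrum.
\end{proof}

\section{Mixing blocks}\label{sec:blocks}

From now on $A=\{a,b,c\}$. We put
\[U=[a]-[c],\qquad \iota(v)=v_a+v_c.\]
We write $e(t)=\exp(2\pi it)$, $\tn t$ for the distance from $t$ to $\Zz$, and $\TV$ for the total variation distance between the laws of two random variables.

Let $\Theta_k(t)=k^{-1}\sum_{j=0}^{k-1}e(jt)$. There is an absolute constant $c_0>0$ such that, for $k\geq2$,
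\begin{equation}\label{eq:kernel}
|\Theta_k(t)|^2\leq(1+c_0k^2\tn t^2)^{-1}.
\end{equation}
For $k\tn t\geq1$ this follows from $|\Theta_k(t)|\leq1/(2k\tn t)$. Otherwise, it follows by keeping the terms with $k/4\leq|j-j'|\leq k/2$ in the identity $1-|\Theta_k(t)|^2=2k^{-2}\sum_{j,j'}\sin^2(\pi(j-j')t)$.

\begin{lemma}\label{lem:run}
Let $x\neq x'$ be letters, $z$ a word not ending in $x$, and $k\geq1$.
\begin{enumerate}
\item The image of any letter under $\sigma_z$ has length at most $2|\sigma_z(x)|$.
\item Let $w\in\sigma_{x'}(A^+)$. The image under $\sigma_{zx^k}$ of each letter of $w$ other than $x$ begins with $\sigma_z(x)^k$. These stretches cover all but a fraction at most $3/k$ of $\sigma_{zx^k}(w)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Appending a letter to $z$ adds one of the three lengths to the other two. By induction, the lengths satisfy the triangle inequalities, and the last letter of $z$ has the shortest image. This proves the first assertion.

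Put $h=|\sigma_z(x)|$. Each letter of $w$ other than $x$ gives $kh$ covered positions and at most $2h$ uncovered ones. Each $x$ gives $h$ uncovered positions. Since $x$ occurs in $w$ no more often than $x'$, the second assertion follows.
\end{proof}

Let $G$ be a word whose first and last letters are different from $b$, and put $V=\sigma_G(b)$. Let $p_0,\ldots,p_{r-1}$ be, in order, the Parikh vectors of the prefixes of $V$ which are followed by $a$ or $c$. Extend this sequence to $\Zz$ by $p_{i+r}=p_i+[V]$. Thus $r=\iota([V])$ and $\iota(p_i)=i$. Let $p$ be chosen uniformly among $p_0,\ldots,p_{r-1}$.

For $\eta>0$, we call $G$ an \emph{$\eta$-mixing block} if the integral linear form $\Phi=\iota\circ M_G^{-1}$ and the vector $p$ satisfy the following conditions:
\begin{enumerate}
\item[M1.] $\Phi([b])=0$ and $\Phi(U)\neq0$.
\item[M2.] $\TV(\Phi(p),\Phi(p)+\Phi(U))\leq\eta$.
\item[M3.] If $\xi\in\Rr^A$ and $|\Ee\,e(\xi\cdot p)|\geq3/4$, then $\tn{\xi\cdot U}\leq\eta+3\tn{\xi_b}$.
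\end{enumerate}

\begin{prop}\label{prop:block}
For any $\eta>0$, every word $Z$ is a factor of an $\eta$-mixing block.
\end{prop}
\begin{proof}
We build $G$ from right to left, starting with $Za$. For the current word $Y$, consider the three values of $\iota\circ M_Y^{-1}$ on the letters. Prefixing a letter $x$ to $Y$ subtracts the value at $x$ from the other two. The greatest common divisor of the three values remains $1$.

We first reach the values $1$ and $-1$. If no value is zero, two of them have the same sign, and the subtractive Euclidean algorithm on these two produces a zero. If two values are $g\neq0$ and $0$, one more step turns them into $g$ and $-g$. The third value is now coprime to $g$. If it is zero, then $g=\pm1$. Otherwise it has the sign of $g$ or of $-g$, and the same procedure applied to this coprime pair produces $1$ and $-1$.

We can thus name the letters $x,y,z$ so that their values are $\pm(1,-1,l)$, with $l\geq0$. Prefix $x^{l+1}$. The values at $z,x,y$ become $\mp(1,-1,l+2)$. Rename the letters and repeat this step until $l$ is as large as we wish and $z=b$. Finally, prefix $x^l$, and call the result $G$. The values at $x,y,b$ are now $\pm(1,-l-1,0)$, so that M1 holds and $|\Phi(U)|=l+2$.

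Fix a large integer $K$, and take $l$ much larger than $K$. Then $G$ begins with
\[x_1^{k_1}x_2^{k_2}\cdots x_K^{k_K}x_{K+1},\qquad l/2\leq k_i\leq l,\]
where $\{x_1,x_2\}=\{a,c\}$, $x_3=b$, and $x_{i+3}=x_i$. Let $Q_i$ be the matrix of the prefix preceding the $i$th run, and put $h_i=Q_i[x_i]$. By construction, $\Phi(h_i)=\pm1$.

Choose a position of $V$ uniformly, and consider its admissible sequence. A run $x^k$ occupying the indices $n,\ldots,n+k-1$ is \emph{free} if $t_n=x$ and $t_{n+k}\neq x$. By Lemma~\ref{lem:run}, the first $K$ runs are all free with probability at least $1-6K/l$. This event implies $t_0\neq b$, so the bound remains valid when we condition on $t_0\neq b$.

Condition further on all the $t_j$ whose indices do not lie strictly between the two ends $n$ and $n+k$ of one of these $K$ runs. In a free run, the number of indices $j\in[n,n+k)$ with $t_j\neq x$ is then uniform in $\{0,\ldots,k-1\}$, independently of the other runs. By \eqref{eq:position}, apart from a mass at most $6K/l$, the law of $p$ is a mixture of translates of the law of
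\begin{equation}\label{eq:sum}
J_1h_1+\cdots+J_Kh_K,
\end{equation}
where the $J_i$ are independent and uniform in $\{0,\ldots,k_i-1\}$.

Let us prove M2. The image of \eqref{eq:sum} under $\Phi$ is $\sum_i\pm J_i$. Its law is a convolution of log-concave sequences, so it is unimodal. Its total variation distance from its translate by $1$ is therefore its largest atom. By Fourier inversion and \eqref{eq:kernel}, that atom is at most
\[\int_{-1/2}^{1/2}(1+c_0l^2t^2/4)^{-K/2}\,dt=O\bigl(1/(l\sqrt K)\bigr).\]
Since $|\Phi(U)|=l+2$, the distance in M2 is $O(K^{-1/2}+K/l)$.

Let us prove M3. For $l\geq24K$, its hypothesis gives $\prod_i|\Theta_{k_i}(\xi\cdot h_i)|\geq1/2$. By \eqref{eq:kernel},
\begin{equation}\label{eq:squares}
\sum_{i=1}^Kk_i^2\tn{\xi\cdot h_i}^2\leq3/c_0.
\end{equation}
Put $x_0=b$, $h_0=[b]$, $d_0=[x_1]-[x_2]=\pm U$, and $d_i=Q_i([x_{i+1}]-[x_{i-1}])$. The $i$th run fixes the image of $x_i$ and adds $k_ih_i$ to the images of the other two letters. Hence, for $1\leq i<K$,
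\[d_i=h_{i+1}-k_ih_i-h_{i-1},\qquad d_{i-1}+d_i=h_i-h_{i-1}.\]
These relations imply
\[\tn{\xi\cdot U}\leq k_i\tn{\xi\cdot h_i}+3\sum_{j=0}^{i+1}\tn{\xi\cdot h_j}.\]
Choose $i<K$ so that the first term is smallest. By \eqref{eq:squares}, the right side is at most $3\tn{\xi_b}+O(K^{-1/2}+K/l)$.

All the implied constants are absolute. Taking $K$ large, and then $l$ large, we obtain M2 and M3.
\end{proof}

Let $G$ be an $\eta$-mixing block. The kernel of $\Phi$ in $\Zz^A$ has the basis $[V]$, $M_GU$, and it contains $[b]$. Hence there are integers $\alpha,\beta$ such that
\begin{equation}\label{eq:relation}
[b]=\alpha[V]+\beta M_GU.
\end{equation}
Here $\beta\neq0$, since $V$ does not begin with $b$. Put $\omega=\iota(M_GU)$. For $i,n\in\Zz$, the form $\iota$ vanishes on $p_i+nM_GU-p_{i+n\omega}$. We can therefore define integers $\nu(i,n)$ and $\kappa(i,n)$ by
\begin{equation}\label{eq:nu}
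p_i+nM_GU-p_{i+n\omega}=\nu(i,n)U+\kappa(i,n)[b].
\end{equation}
Applying $\Phi$, we get
\[\nu(i,n)=\frac{\Phi(p_i)-\Phi(p_{i+n\omega})}{\Phi(U)}.\]
In particular, $\nu$ has period $r$ in each variable.

\begin{example}
The word $G=ccaa$ satisfies M1. One has $V=ccaccaccb$, $\Phi(v)=3v_a-v_c$, $r=8$, and $\omega=-4$. The values $\Phi(p_i)$ are $0,-1,-2,1,0,-1,2,1$, and the values $\nu(i,1)$ are $0,0,-1,0,0,0,1,0$.
\end{example}

\begin{lemma}\label{lem:nu}
If $i$ and $n$ are independent and uniform modulo $r$, then $\TV(\nu,\nu+1)\leq\eta$, where $\nu=\nu(i,n)$.
\end{lemma}
\begin{proof}
Let $g=\gcd(r,\omega)$, so that $\iota(\ker\Phi)=g\Zz$. As $[b]\in\ker\Phi$, each of the conditions $\iota(v)\in g\Zz$ and $\Phi(v)\in\Phi(U)\Zz$ is equivalent to $v\in\ker\Phi+\Zz U$. Thus $i\equiv i'\pmod g$ if and only if $\Phi(p_i)\equiv\Phi(p_{i'})\pmod{\Phi(U)}$.

Given the class of $i$ modulo $g$, the residues of $i$ and $i'=i+n\omega$ modulo $r$ are independent and uniform in that class. Condition on $i'$. The distance between the conditional laws of $\nu$ and $\nu+1$ is then the distance between the law of $\Phi(p)$, conditioned on the corresponding class modulo $\Phi(U)$, and its translate by $\Phi(U)$. The average of these distances is the left side of M2.
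\end{proof}

\section{A balanced word with mixed spectrum}\label{sec:counter}

Let $Z_0,Z_1,\ldots$ be a list of all the words of $A^*$. We choose successively $\eta_j$-mixing blocks $G_j$ having $Z_j$ as a factor. The objects attached to $G_j$ are denoted by $V_j$, $r_j$, $\alpha_j$, $\beta_j$, and $\nu_j$. The tolerances are
\[\eta_j=2^{-j-3}/r_{j-1},\qquad\text{where }r_{-1}=1.\]
Once all the blocks are chosen, we set
\[\Delta=b^{N_0}G_0\,b^{N_1}G_1\,b^{N_2}G_2\cdots,\qquad s=\psi(\Delta).\]
Below, the words \emph{for large $N_j$} mean that each $N_j$ exceeds a bound depending only on $j$ and on the blocks. Finitely many requirements of this kind will be made, and we assume that they all hold.

Let $m_j$ be the length of the prefix of $\Delta$ preceding $b^{N_j}$, and put
\[B_j=\tau_{m_j}(b),\qquad U_j=M_{m_j}U,\qquad M'_j=M_{m_j+N_j}.\]
Then
\begin{equation}\label{eq:images}
M'_j[b]=[B_j],\quad M'_jU=U_j,\quad M'_j[V_j]=[B_{j+1}],\quad M'_jM_{G_j}U=U_{j+1}.
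\end{equation}
By Lemma~\ref{lem:run}, $|\hg{U_j}|\leq2|B_j|$.

Define functions $\gamma_j:\Zz\to[0,1]$ as follows. The function $\gamma_0$ is the indicator of $\{0\}$, and
\[\gamma_{j+1}(n)=\frac1{r_j}\sum_{i=0}^{r_j-1}\gamma_j(\nu_j(i,n)).\]
Thus $\gamma_{j+1}$ has period $r_j$, and its mean is $\bar\gamma_{j+1}=\Ee\,\gamma_j(\nu_j)$. By Lemma~\ref{lem:nu}, $\bar\gamma_1=\Pp(\nu_0=0)\leq\eta_0$. For $j\geq1$, the same lemma shows that $\Ee\,\gamma_j(\nu_j)$ and $\Ee\,\gamma_j(\nu_j+k)$ differ by at most $k\eta_j$. Averaging over $0\leq k<r_{j-1}$, we get $\bar\gamma_{j+1}\leq\bar\gamma_j+2^{-j-3}$. Hence for each $j\geq1$ there is an integer $n_j$ such that
\begin{equation}\label{eq:nj}
0\leq n_j<r_{j-1},\qquad\gamma_j(n_j)\leq1/4.
\end{equation}
We put $v_j=n_jU_j$.

\begin{lemma}\label{lem:small}
The word $s$ is balanced, and $\pi v_j\to0$.
\end{lemma}
\begin{proof}
The vector $H_n$ is constant along a run of $\Delta$. By \eqref{eq:u} and Lemma~\ref{lem:simplex}, the sum of $\|\pi H_n\|$ over a run starting at an index at least $m$ is at most $\diam T_m$. In particular, $\|\pi[B_j]\|\leq1/N_j$. From \eqref{eq:relation} and \eqref{eq:images} we get $[B_j]=\alpha_j[B_{j+1}]+\beta_jU_{j+1}$, so that
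\begin{equation}\label{eq:Uj}
\|\pi U_{j+1}\|\leq1/N_j+|\alpha_j|/N_{j+1}.
\end{equation}
For large $N_j$, this gives $\pi v_j\to0$.

Let $m=m_j+N_j$. By \eqref{eq:u}, $u_m(a)-u_m(c)=\pi U_j$ and $u_m(b)-u(m)=\pi[B_j]$. As $a_m\neq b$, one has $q_m(b)\leq1/2$. Hence \eqref{eq:harmonic} shows that $u_m(b)$ lies within $2/N_j$ of the segment joining the other two vertices of $T_m$. Thus $\diam T_m\leq\|\pi U_j\|+2/N_j$.

The sum of $\|\pi H_n\|$ over the factor $G_jb^{N_{j+1}}$ is therefore at most
\[(|G_j|+1)(\|\pi U_j\|+2/N_j).\]
By \eqref{eq:Uj}, these numbers are summable for large $N_j$. Hence $\delta(s)$ is finite.
\end{proof}

\begin{lemma}\label{lem:far}
For all $j\geq1$ one has $D(v_j)\geq1/2$.
\end{lemma}
\begin{proof}
Let $\cB_j$ be the two-sided periodic broken line of $B_j$. It consists of the Parikh vectors of the prefixes of $B_j$ and their translates by $\Zz[B_j]$. Let $c_j(v)$ be the proportion of points $q\in\cB_j$ such that $q+v\in\cB_j$. This depends only on $v$ modulo $[B_j]$. Since $\cB_0=\Zz[b]$, one has $c_0(nU_0)=\gamma_0(n)$. We claim that
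\begin{equation}\label{eq:recursion}
c_{j+1}(nU_{j+1})=\frac1{r_j}\sum_{i=0}^{r_j-1}c_j(\nu_j(i,n)U_j)+O(1/N_j),
\end{equation}
where the implied constant depends only on $G_j$ and $n$.

Let $p_i$, $\omega$, and $\kappa$ refer to $G_j$. Each letter $a$ or $c$ of $V_j$ produces a stretch $B_j^{N_j}$ in $B_{j+1}$. Thus $\cB_{j+1}$ contains the distinct points
\[M'_jp_i+q,\qquad i\in\Zz,\quad q\in\cB_j,\quad 0\leq\hg q<N_j|B_j|.\]
By Lemma~\ref{lem:run}, at most $2|V_j||B_j|$ points in each period are left out. By \eqref{eq:nu} and \eqref{eq:images},
\[M'_jp_i+q+nU_{j+1}=M'_jp_{i+n\omega}+q+w,\qquad w=\nu_j(i,n)U_j+\kappa(i,n)[B_j].\]
The height of $w$ is $O(|B_j|)$. So, for all but $O(|B_j|)$ choices of $q$, the height of $q+w$ also lies in $[0,N_j|B_j|)$. For these $q$, the displayed point belongs to $\cB_{j+1}$ if and only if $q+w\in\cB_j$, because each line has only one point of a given height. This proves \eqref{eq:recursion}.

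Put $\Lambda_j=\max\{r_{j-1},\max|\nu_j|\}$. For large $N_j$, the error in \eqref{eq:recursion} is at most $2^{-j-4}$ whenever $|n|\leq\Lambda_{j+1}$. By induction,
\[|c_j(nU_j)-\gamma_j(n)|\leq\sum_{k<j}2^{-k-4}\leq1/8\qquad\text{for }|n|\leq\Lambda_j.\]
Together with \eqref{eq:nj}, this gives $c_j(v_j)\leq3/8$.

By Lemma~\ref{lem:run}, disjoint stretches $B_j^{N_j}$ cover all of $s$ except for a set of density at most $3/N_j$. Since $|\hg{v_j}|\leq2r_{j-1}|B_j|$, we obtain
\[1-D(v_j)\leq c_j(v_j)+(3+2r_{j-1})/N_j.\]
For large $N_j$ this is at most $1/2$.
\end{proof}

The next proof begins with the usual necessary condition for eigenvalues of systems built from towers (cf.~\cite{CFM}).

\begin{lemma}\label{lem:eigen}
If $e(\theta)$ is an eigenvalue of $(\Omega,S,\mu)$, then $\tn{\theta\hg{v_j}}\to0$.
\end{lemma}
\begin{proof}
With $p_i$ referring to $G_j$, let
\[Y_j=\{\hg{M'_jp_i}+k|B_j|\mid0\leq i<r_j,\ 0\leq k<N_j\}.\]
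These are the starting positions of disjoint copies of $B_j$ in $B_{j+1}$. For large $N_j$ they cover a fraction $1-o(1)$ of $B_{j+1}$. We first show that the mean of $e(\theta y)$ over $y\in Y_j$ tends to $1$ in modulus.

Let $F$ be an eigenfunction of modulus $1$. Fix $\epsilon>0$, and choose a function $g$ depending on finitely many coordinates such that $\int|F-g|\,d\mu<\epsilon$. By the ergodic theorem there is $x\in\Omega$ for which the errors
\[|g(S^kx)-F(x)e(k\theta)|,\qquad k\geq0,\]
have mean less than $\epsilon$. For every $n$, a tail of $x$ is an image under $\tau_n$. By Lemma~\ref{lem:run}, disjoint copies of $B_{j+1}$ cover a fraction $1-o(1)$ of this tail. So, for large $j$, the mean error on one such copy is less than $2\epsilon$.

Inside this copy, consider the positions $y+k$ with $y\in Y_j$ and $0\leq k<|B_j|$. For all but a bounded number of $k$, the value of $g$ there does not depend on $y$. For large $j$, one of these $k$ has mean error over $y$ less than $4\epsilon$. The numbers $e(\theta y)$ are then at mean distance less than $4\epsilon$ from a single complex number. Hence their mean has modulus at least $1-8\epsilon$, as required.

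Define $\xi$ by $\xi\cdot v=\theta\hg{M'_jv}$. The mean of $e(\theta y)$ equals $\Theta_{N_j}(\xi_b)\,\Ee\,e(\xi\cdot p)$. For large $j$, both factors therefore have modulus at least $3/4$. By \eqref{eq:kernel}, $\tn{\xi_b}=O(1/N_j)$. Condition M3 then gives $\tn{\theta\hg{U_j}}\leq\eta_j+O(1/N_j)$. Multiplying by $n_j<r_{j-1}$, we get
\[\tn{\theta\hg{v_j}}\leq2^{-j-3}+O(r_{j-1}/N_j),\]
with an absolute implied constant. For large $N_j$ this tends to $0$.
\end{proof}

\begin{thm}\label{thm:counter}
There is a word $\Delta\in\{a,b,c\}^\omega$, having every finite word as a factor, with the following property. For each finite word $Z$, the Arnoux-Rauzy word $\psi(Z\Delta)$ is balanced and does not have pure discrete spectrum.
\end{thm}
\begin{proof}
Take $\Delta$ as above, and first let $Z$ be empty. The word $s$ is balanced by Lemma~\ref{lem:small}. Suppose that it has pure discrete spectrum. By Lemma~\ref{lem:eigen}, $F\circ S^{\hg{v_j}}\to F$ in $L^2(\mu)$ for each eigenfunction $F$, and hence for each $F\in L^2(\mu)$. Since $\pi v_j\to0$, the functions
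\[\varphi\circ S^{\hg{v_j}}-\varphi-\pi v_j\]
tend to $0$ in measure. They take their values in the lattice $\Gamma$, so $D(v_j)\to0$ by \eqref{eq:D}. This contradicts Lemma~\ref{lem:far}.

For general $Z$, use the vectors $M_Zv_j$. The word $\psi(Z\Delta)$ is balanced by Lemma~\ref{lem:balance}. The projection of $M_Zv_j$ is a fixed linear image of $\pi v_j$, so it tends to $0$. The proof of Lemma~\ref{lem:eigen} applies unchanged, with $\sigma_Z(B_j)$ in place of $B_j$. It remains to see that the densities of disagreement stay away from $0$, and for this we may prefix one letter $x$ at a time.

The new broken line is $\cL'=M_x\cL+\{0,[x]\}$, and $M_x\cL$ is the set of $q\in\cL'$ such that $q+[x]\in\cL'$. Let $p\in\cL$ and $p+v\notin\cL$. Then the translation by $M_xv$ moves one of the points $M_xp$ and $M_xp+[x]$ out of $\cL'$. Each point arises in this way at most twice, and $M_x$ at most doubles the heights of the points of $\cL$. The new density is therefore at least $D(v)/4$.
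\end{proof}

The subshifts in the theorem have a minimal translation of the two-dimensional torus as a topological factor. Their spectrum thus has both a non-trivial discrete part and a continuous part. Their Rauzy fractals are compact, but do not tile the plane under $\Gamma$. By Theorem~\ref{thm:coding}, the balance constants of their derived words tend to infinity.

No ternary Arnoux-Rauzy word is $1$-balanced \cite{PV}, so the constant in the next corollary is the least possible. The estimate used in its proof is of the kind by which the Tribonacci word was shown to be $2$-balanced in \cite{RSZ}.

\begin{cor}\label{cor:two}
For all sufficiently large $n$, the word $\psi((abc)^n\Delta)$ is $2$-balanced and does not have pure discrete spectrum.
\end{cor}
\begin{proof}
Consider the series \eqref{eq:delta} for this word. By Lemma~\ref{lem:simplex}, $\diam T_k$ decreases geometrically for $k\leq3n$, uniformly in $n$. By \eqref{eq:u}, the norm of $L_{3n}$ is $O(\diam T_{3n})$. Hence the terms with $k\geq3n$ contribute $O(\delta(s)\diam T_{3n})$, which tends to $0$. By the Perron-Frobenius theorem, the frequency vector tends to that of the Tribonacci word $t$. Dominated convergence now gives $\delta(\psi((abc)^n\Delta))\to\delta(t)$.

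For $t$ one has $f=(\zeta^{-1},\zeta^{-2},\zeta^{-3})$, where $\zeta=1.839286\ldots$ is the real root of $x^3-x^2-x-1$. Moreover, $H_0=[a]$, $H_1=[ab]$, $H_2=[abac]$, and $H_{k+3}=H_{k+2}+H_{k+1}+H_k$. For the three letters, the sums of the first twelve terms of \eqref{eq:delta} are less than $1.21$, $1.36$, and $1.40$.

Each coordinate of $\pi H_k$ is a combination of the $k$th powers of the two complex roots, whose modulus is $\zeta^{-1/2}<0.74$. Determining the coefficients from $k=0,1$ gives $\|\pi H_k\|\leq0.67\cdot0.74^k$. The remaining terms thus add up to less than $0.07$. Hence $\delta(t)<3/2$, and the result follows from Lemma~\ref{lem:balance}.
\end{proof}

We finally recall the terms used in the conjecture of \cite{BST}. A sequence of substitutions is \emph{primitive} if, from each index on, some product of consecutive matrices is positive. It is \emph{algebraically irreducible} if, from each index on, all sufficiently long such products have irreducible characteristic polynomials. It is \emph{recurrent} if each of its prefixes occurs in it again.

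\begin{cor}
There is a primitive, algebraically irreducible, and recurrent sequence of unimodular substitutions over three letters, with a $2$-balanced language, whose subshift is not measurably conjugate to any translation of a compact abelian group. In particular, the $S$-adic Pisot conjecture of \cite{BST} is false.
\end{cor}
\begin{proof}
Take the sequence of substitutions $\sigma_x$ given by a directive word of Corollary~\ref{cor:two}. It is recurrent, since every finite word occurs in $\Delta$. If $z$ is complete, then $M_z$ is positive, so the sequence is primitive.

Suppose that $z$ is complete and that the characteristic polynomial of $M_z$ is reducible. As it is cubic and $\det M_z=1$, it has a root $\pm1$, with an integral left eigenvector $k$. The word $\psi(z^\omega)$ is balanced by Corollary~\ref{cor:average}. Its frequency vector is the Perron eigenvector of $M_z$, and is therefore orthogonal to $k$. This contradicts Lemma~\ref{lem:balance}. Hence the sequence is algebraically irreducible, and the assertion follows from Corollary~\ref{cor:two}.
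\end{proof}

\end{document}
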